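\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fv}{\mathfrak v}
\newcommand{\Sch}{\mathfrak S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
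\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{Exact asymptotics of archimedean Whittaker functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70; Secondary 22E45, 14M15}
\keywords{Whittaker functions, Kirillov model, Schubert classes, archimedean $L$-factors}

\begin{abstract}
Let $\pi$ be any irreducible generic representation of a quasi-split real reductive group. We determine the restriction of its Whittaker model to the maximal torus, including every exponent and every logarithmic term in the asymptotic expansions. The answer is given by Schubert calculus on the dual group. We deduce the exact pole orders of the Hecke integrals along any dominant cocharacter in terms of the Langlands parameter of $\pi$.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

The poles of a local zeta integral come from the behavior of Whittaker functions near the boundary of the torus. For $\GL_2$, this behavior is recorded by the Kirillov model \cite{JL}. For $\GL_n$ over a non-archimedean field, Cogdell and Piatetski-Shapiro \cite{CPS} related it to derivatives and based their method of exceptional poles on this relation; see also \cite{CS,LM,Mat}.

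Less is known over archimedean fields. Whittaker functions have asymptotic expansions governed by the Jacquet module \cite{GW}, \cite[Chapter~15]{Wal}. For $\GL_n$ they are sums of finite functions times Schwartz functions \cite{JS}. These results list the terms that may occur, but do not decide which of them do. The explicit archimedean theory of derivatives in \cite{CC,Chai} assumes general position. So do the recent factorizations of Rankin--Selberg and Asai $L$-functions into exceptional factors by Jo, Nadimpalli and Yadav \cite{JNY} and by Yadav \cite{Yad}. For $\GL_n(\C)$, this hypothesis excludes all logarithmic terms and all cohomological representations. In this paper we find the exact asymptotics for every irreducible generic representation of every quasi-split real group.

Let $G$ be a connected quasi-split reductive group over $\R$. Fix a Borel subgroup $B=TN$ with modulus character $\delta$, and a nondegenerate unitary character $\psi$ of $N(\R)$. Roots are absolute roots, and $\sigma$ denotes the action of complex conjugation on them. An element $\beta$ of the root lattice gives a character $e^\beta$ of $T(\R)$. Choose representatives $\alpha_1,\dots,\alpha_r$ for the $\sigma$-orbits of simple roots, and put
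\[
z(t)=(e^{\alpha_1}(t),\dots,e^{\alpha_r}(t))\in\fv=F_1\times\dots\times F_r,
\]
where $F_i=\R$ if $\sigma\alpha_i=\alpha_i$ and $F_i=\C$ otherwise. Let $\log\colon T(\R)\to\fa$ be the projection to the Lie algebra of the split part of $T$. We write $\ft$ for the complexified Lie algebra of $T(\R)$ and $\Omega$ for the Weyl group.

Let $\chi$ be a character of $T(\R)$ with differential $\lambda=d\chi\in\ft^*$, and let $I(\chi)$ be the normalized principal series. We call $\chi$ and $\lambda$ \emph{dominant} if $\langle\lambda,\alpha^\vee\rangle\notin\Z_{<0}$ for all roots $\alpha>0$. For $w$ in the integral Weyl group $\Omega(\lambda)$, put
\[
\chi_w=\chi\, e^{w^{-1}\lambda-\lambda}.
\]
Let $\Sch_w\in S(\ft)$ be a Schubert polynomial for $w$, and let $\partial(\Sch_w)$ be the corresponding differential operator with constant coefficients. Finally, let $D_\chi$ be the product of the positive roots along which $\chi$ is algebraic, viewed as a polynomial on $\fa$. Precise definitions are given in Section~\ref{s2}. Our main result is the following.

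\begin{thm}\label{main}
Let $\pi$ be an irreducible $\psi$-generic representation of $G(\R)$, and let $\cE(\pi)$ be the set of dominant characters $\chi$ such that $\pi$ is a constituent of $I(\chi)$. A function on $T(\R)$ is the restriction of an element of the Whittaker model $\cW(\pi,\psi)$ if and only if it has the form
\[
\delta(t)^{1/2}\sum_{\chi\in\cE(\pi)}\ \sum_{w\in\Omega(d\chi)}
\chi_w(t)\,\bigl(\partial(\Sch_w)D_\chi\bigr)(\log t)\,\varphi_{\chi,w}(z(t))
\]
with Schwartz functions $\varphi_{\chi,w}\in\cS(\fv)$.
\end{thm}

The set $\cE(\pi)$ is finite, and \eqref{eq:E} computes it from any one principal series containing $\pi$.

For example, let $\pi=\chi_1\times\dots\times\chi_n$ be an irreducible principal series of $\GL_n(\C)$, with $\chi_i(x)=x^{a_i}\bar x^{b_i}$. In general position, the theorem gives the $n!$ permutations of the $\chi_i$ and no logarithms. At the other extreme, suppose that all $a_i-a_j$ are integers. Arrange the $a_i$ and, separately, the $b_i$ by decreasing real part. The coefficients of the Schwartz functions are then, up to scalars,
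\[
\prod_{i=1}^n t_i^{a_{u(i)}}\bar t_i^{\,b_{w(i)}}\cdot
\Bigl(\partial(\Sch_u\Sch_w)\prod_{i<j}(x_i-x_j)\Bigr)\Big|_{x_i=\log|t_i|},
\qquad u,w\in S_n.
\]
Such a term is nonzero exactly when $u\le w_0w$ in the Bruhat order. Its logarithmic part is the degree polynomial of a Richardson variety; these polynomials were studied in \cite{PS}.

The proof of Theorem~\ref{main} has three steps. We first compute the terms with a dominant exponent by deforming the Jacquet integral and using Shahidi's formula for local coefficients. The main step is to pass to all other exponents. It rests on Theorem~\ref{schubert}, which determines the annihilator of each weight component of a Whittaker vector in terms of Schubert classes. The appearance of the coinvariant algebra there is suggested by Soergel's theory \cite{Soe} and by Backelin's interpretation of it through Whittaker vectors \cite{Bac,AB}, although we do not use their results. Finally, we pass from formal expansions to functions by means of Borel's lemma and Nakayama's lemma.

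We apply Theorem~\ref{main} to poles of zeta integrals. For a dominant cocharacter $\omega$ of $T$ defined over $\R$, consider the Hecke integrals
\[
Z_\omega(s,W,\Phi)=\int_{\R^\times}(\delta^{-1/2}W)(\omega(x))\,\Phi(x)\,|x|^s\,d^\times x,
\qquad W\in\cW(\pi,\psi),\quad \Phi\in\cS(\R).
\]
Let $(r_\omega,V_\omega)$ be the irreducible representation of ${}^LG=G^\vee\rtimes\langle\sigma\rangle$ of highest weight $\omega$ in which $\sigma$ fixes a highest weight vector $v_\omega$. Let $Y_\omega=G^\vee\cdot\C v_\omega$ be the cone of highest weight vectors. Let $\phi\colon\C^\times\sqcup j\C^\times\to{}^LG$ be the Langlands parameter of $\pi$. Write $\phi(x)=x^\Lambda\bar x^{\Lambda'}$ for $x\in\C^\times$, and put
\begin{equation}\label{eq:Vs}
y=\exp(\pi i\Lambda)\phi(j),\qquad
V_\omega(s)=\ker(y-e^{-\pi is})\cap\bigoplus_{k\in\Z_{\ge0}}\ker(\Lambda+s+k)\subseteq V_\omega .
\end{equation}
The order of the pole of $L(s,\pi,r_\omega)$ at $s_0$ is $\dim V_\omega(s_0)$; see Section~\ref{s6}.

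\begin{thm}\label{poles}
Let $\pi$ be as in Theorem~\ref{main}. The integrals $Z_\omega(s,W,\Phi)$ converge in a right half-plane and continue meromorphically to $\C$. Their maximal pole order at $s_0\in\C$ is
\[
\dim\bigl(Y_\omega\cap V_\omega(s_0)\bigr).
\]
In particular, $Z_\omega(s,W,\Phi)/L(s,\pi,r_\omega)$ is entire.
\end{thm}

Thus every highest weight representation $r_\omega$ has a family of integrals that detects a geometrically defined part of its $L$-factor. When $Y_\omega=V_\omega$, this part is the whole $L$-factor. That happens for the standard $L$-factors of $\GL_n$ and split $\operatorname{SO}_{2n+1}$, and for the spinor $L$-factor of $\operatorname{GSp}_4$. For the Asai $L$-factor, $Y_\omega$ consists of the tensors of rank at most one.

Section~\ref{s2} collects the notation and the results that we quote. Section~\ref{s3} constructs the expansions and computes their dominant terms. Section~\ref{s4} contains the algebraic theorem on Whittaker vectors. Theorems~\ref{main} and~\ref{poles} are proved in Sections~\ref{s5} and~\ref{s6}, respectively.

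\section{Notation and Preliminaries}\label{s2}

All representations of $G(\R)$ are Casselman--Wallach representations of finite length. We write $\fg,\fb,\fn$ for the complexified Lie algebras of $G(\R),B(\R),N(\R)$. A polynomial on $\fa$ is regarded as a polynomial on $\ft$ through $\log$, so that $\partial(c)$ acts on it for every $c\in S(\ft)$. A finite-dimensional space of polynomials that is stable under differentiation is determined by its annihilator in $S(\ft)$.

Let $Q$ be the root lattice and $Q^+$ the set of sums of positive roots. For $\beta\in Q^+$, we write $\nu\le\nu+\beta$ for weights and $\eta\le\eta e^\beta$ for characters. The \emph{class} of a character $\chi$ is $\{\chi e^\beta:\beta\in Q\}$. The group
\[
\Omega(\lambda)=\{w\in\Omega:w\lambda-\lambda\in Q\}
\]
is the Weyl group of the system of integral roots $\{\alpha:\langle\lambda,\alpha^\vee\rangle\in\Z\}$. We give it the corresponding length function and Bruhat order. The class of $\chi$ contains exactly one dominant character with differential in $\Omega\,d\chi$, which we denote by $\chi^+$. We shall prove, along with Theorem~\ref{main}, that
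\begin{equation}\label{eq:E}
\cE(\pi)=\{(u\chi_0)^+:u\in\Omega^\sigma\}
\quad\text{whenever $\pi$ is the generic constituent of $I(\chi_0)$.}
\end{equation}

Let $C_\lambda$ be the quotient of $S(\ft)$ by the ideal generated by the $\Omega(\lambda)$-invariants without constant term. It is the cohomology ring of the flag variety $\cB_\lambda$ of the connected centralizer $G^\vee_\lambda$ of $\exp(2\pi i\lambda)$ in $G^\vee$. For $w\in\Omega(\lambda)$, let $\cB^w\subseteq\cB_\lambda$ be the closure of the orbit of the point $w$ under the opposite Borel subgroup. Choose a homogeneous $\Sch_w\in S(\ft)$ representing its class. The $\Sch_w$ form a basis of $C_\lambda$, and those indexed by an upper set in the Bruhat order span an ideal \cite{BGG}. The equivariant Schubert classes \cite{KK} give polynomials $\widetilde\Sch_w$ on $\ft^*\times\ft^*$ such that
\begin{equation}\label{eq:double}
\widetilde\Sch_w(\,\cdot\,,0)=\Sch_w\ \text{ in }C_\lambda,
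\qquad
\widetilde\Sch_w(u^{-1}\mu,\mu)=0\ \text{ for }u\in\Omega(\lambda),\ u\not\ge w.
\end{equation}

Let $O=\{\alpha,\sigma\alpha\}$ be a $\sigma$-orbit of positive roots. Put
\[
\chi_O(x)=
\begin{cases}
\chi\bigl(\alpha^\vee(x)\,(\sigma\alpha)^\vee(\bar x)\bigr),\quad x\in\C^\times,&\text{if }\sigma\alpha\ne\alpha,\\
\chi(\alpha^\vee(x))\operatorname{sgn}(x)^{\varepsilon},\quad x\in\R^\times,&\text{if }\sigma\alpha=\alpha.
\end{cases}
\]
Here $\varepsilon=1$ if $\alpha=\beta+\sigma\beta$ for some root $\beta$, and $\varepsilon=0$ otherwise. We call $O$ \emph{resonant} for $\chi$ if $\chi_O$ is algebraic, that is, of the form $x^a\bar x^b$ or $x^a$ with $a,b\in\Z$. Define
\[
D_\chi=\prod_{O\text{ resonant}}\alpha|_\fa,
\qquad
L(s,\chi)=\prod_{\text{all }O}L(s,\chi_O),
\]
where $L(s,\chi_O)$ is Tate's factor. Recall that Tate's factor of a character has a pole at $s=0$, necessarily simple, exactly when the character is $x^{-a}\bar x^{-b}$ or $x^{-a}$ with $a,b\in\Z_{\ge0}$. For $\mu\in\fa_\C^*$, put $\chi[\mu](t)=\chi(t)\exp\mu(\log t)$.

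Let $\pi$ be a representation with Harish-Chandra module $V$. Its Jacquet module is
\[
M(\pi)=\bigcup_k(V/\fn^kV)^*.
\]
We regard it as a \emph{right} module for $\fg$ and $T(\R)$. It is the direct sum of the finite-dimensional generalized eigenspaces $M_\eta(\pi)$ for the characters $\delta^{1/2}\eta$. We use the following known results.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The module $V$ is finitely generated over $U(\fn)$. The functor $M$ is exact and faithful. A nonzero $\fn$-invariant eigenvector in $M_\chi(\pi)$ gives a nonzero map $\pi\to I(\chi)$ \cite[Chapters~3, 4 and~11]{Wal}.

\item\label{F2} By Osborne's character formula, proved in \cite{HS},
\[
\sum_\eta\dim M_\eta(I(\chi))\,\eta=\sum_{u\in\Omega^\sigma}u\chi\prod_{\alpha>0}(1-e^\alpha)^{-1}.
\]

\item\label{F3} An irreducible representation has at most one continuous $\psi$-Whittaker functional up to scalars. Each $I(\chi)$ has exactly one $\psi$-generic constituent, counted with multiplicity \cite[Sections~8--9]{CHM}. The Jacquet integral $\ell^{\chi[\mu]}(v)=\int_{N(\R)}v(w_0^{-1}n)\psi^{-1}(n)\,dn$ extends to an entire family of continuous Whittaker functionals on $I(\chi[\mu])$ \cite[15.4.1]{Wal}.

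\item\label{F4} Let $A\colon I(\chi)\to I(w_0\chi)$ be the standard intertwining operator. Then
\[
\ell^\chi=\epsilon(\chi)\,\frac{L(1,\chi^{-1})}{L(0,\chi)}\;\ell^{w_0\chi}\circ A,
\]
where $\epsilon(\chi[\mu])$ is entire and nowhere zero \cite[Theorem~3.1]{Sha}, \cite[Section~3]{KS}.

\item\label{F5} Suppose that a $\fg$-module has an infinitesimal character and contains a nonzero eigenvector for a nondegenerate character of $\fn$. Then its annihilator is \emph{minimal}, that is, generated by a maximal ideal of $Z(\fg)$ \cite[Theorem~3.9]{Kos}. In particular, an irreducible generic representation has minimal annihilator.
\end{enumerate}

An \emph{induced torus} is a product of copies of $\mathbb G_m$ and $\operatorname{Res}_{\C/\R}\mathbb G_m$.

\begin{lemma}
It suffices to prove Theorems~\ref{main} and~\ref{poles} and formula \eqref{eq:E} when the center $Z$ of $G$ is an induced torus.
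\end{lemma}

\begin{proof}
Embed $Z$ in an induced torus $\widetilde Z$, and put $\widetilde G=(G\times\widetilde Z)/Z$. Choose $\chi_0$ such that $\pi$ is a constituent of $I(\chi_0)$, and extend it to a character $\widetilde\chi_0$ of $\widetilde T(\R)$. Then $I(\widetilde\chi_0)$ restricts to $I(\chi_0)$. The subgroup $G(\R)\widetilde Z(\R)$ is normal of finite index in $\widetilde G(\R)$. Hence the generic constituent $\widetilde\pi$ of $I(\widetilde\chi_0)$ restricts to a direct sum of constituents of $I(\chi_0)$. By \ref{F3}, the only $\psi$-generic summand is $\pi$. So restriction maps $\cW(\widetilde\pi,\psi)$ onto $\cW(\pi,\psi)$.

By \eqref{eq:E} for $\widetilde\pi$, the set $\cE(\widetilde\pi)$ restricts onto the right side of \eqref{eq:E}, which is therefore contained in $\cE(\pi)$. The reverse inclusion follows from \ref{F2}, since $M(\pi)\neq0$. The objects $\chi_w$, $\Sch_w$, $D_\chi$ and $z$ are compatible with restriction. Finally, $\phi$ is the projection of the parameter of $\widetilde\pi$ \cite[10.3]{Bor}, and the representation $r_\omega$ of ${}^L\widetilde G$ factors through ${}^LG$.
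\end{proof}

\emph{From now on, $Z$ is an induced torus.} The torus $T/Z$ is also induced, so the extension splits and $T=Z\times T'$. The map $z$ identifies $T'(\R)$ with $\prod_iF_i^\times$.

Applying \eqref{eq:Vs} to the parameter of a character $\chi$ gives an element $y_\chi\in T^\vee\sigma$. It is well defined up to $T^\vee$-conjugacy, and $y_\chi^2=\exp(2\pi i\,d\chi)$. Its conjugacy class is the scalar $(-1)^\varepsilon e^{\pi ia}$ for the character $|x|^a\operatorname{sgn}^\varepsilon$ of $\R^\times$. It is determined by $e^{2\pi ia}$ for the character $x^a\bar x^b$ of $\C^\times$. Hence $y_\chi$ and $y_{\chi'}$ are $T^\vee$-conjugate exactly when $\chi'/\chi$ is algebraic.

\begin{lemma}\label{dual}
Let $K$ be the centralizer of $y_\chi$ in $G^\vee$, and let $\Omega_\chi$ be the stabilizer in $\Omega^\sigma$ of the class of $\chi$. Then $K$ is connected and reductive, with maximal torus $(T^\vee)^\sigma$ and Weyl group $\Omega_\chi$. Its positive roots are the restrictions of the $\alpha^\vee$, one for each resonant orbit. Thus $\Omega_\chi$ is a reflection group on $\fa$, and $D_\chi$ is a positive multiple of the product of the positive coroots of $K$.
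\end{lemma}

\begin{proof}
The derived group of $G^\vee$ is simply connected, so its intersection with $K$ is connected and reductive \cite[Section~8]{St68}. The image of $K$ in $Z^\vee$ lies in the connected group $(Z^\vee)^\sigma$, which is the image of a central torus in $K$. So $K$ is connected. Its maximal torus is $(T^\vee)^\sigma$, and $K\cap B^\vee$ is a Borel subgroup.

The Weyl group of $K$ consists of the $u\in\Omega^\sigma$ for which $y_{u\chi}$ is $T^\vee$-conjugate to $y_\chi$. This means that $u\chi/\chi$ is algebraic. As $u\chi/\chi$ is trivial on $Z(\R)$, it means that $u\in\Omega_\chi$.

If $\sigma\alpha=\alpha$, then $\sigma$ acts on the root space of $\alpha^\vee$ by $(-1)^\varepsilon$, so $y_\chi$ acts by $y_{\chi_O}$. Otherwise $y_\chi$ exchanges the two root spaces attached to $O$, and its square acts by $\exp(2\pi i\langle d\chi,\alpha^\vee\rangle)$. In both cases the fixed space has dimension one if $O$ is resonant, and is zero otherwise.
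\end{proof}

\section{Asymptotic Expansions and Their Dominant Terms}\label{s3}

In this section, $\pi$ is a representation with an infinitesimal character and a central character, and $\ell$ is a continuous Whittaker functional on it. Put
\[
f_v(t)=\delta(t)^{-1/2}\ell(\pi(t)v).
\]
This function is determined by its restriction to $T'(\R)$. We write $\psi$ also for its differential. For a positive root vector $X_\alpha$,
\begin{equation}\label{eq:mult}
f_{X_\alpha v}=\psi(X_\alpha)\,e^\alpha f_v .
\end{equation}

A \emph{finite function} is a linear combination of functions $\eta(t)p(\log t)$, with $\eta$ a character and $p$ a polynomial. Let $\cA$ be the space of finite sums $\sum\xi_j\varphi_j$, where the $\xi_j$ are finite functions on $T'(\R)$ and $\varphi_j\in\cS(\fv)$. For $S\subseteq\{1,\dots,r\}$, put $T_S=\prod_{i\in S}F_i^\times$. Replacing each $\varphi_j$ by its Taylor series in the variables $z_S$ gives the asymptotic expansion of $f\in\cA$ as $z_S\to0$:
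\[
E_Sf=\sum_\theta\theta(z_S)\,p_\theta(\log z_S;z_{S^c}).
\]
Here $\theta$ runs over characters of $T_S$. Each $p_\theta$ is a polynomial whose coefficients lie in the space $\cA$ for the remaining variables. The expansion depends only on $f$. Expanding its coefficients further gives $E_{S'}f$ for $S'\supseteq S$.

Let $(H_\alpha)$ be the basis of the complexified Lie algebra of $T'(\R)$ dual to the simple roots. These elements act as the operators $z_i\partial/\partial z_i$ and, when $F_i=\C$, $\bar z_i\partial/\partial\bar z_i$. Put $H=\sum H_\alpha\in\fa$. The \emph{order} of a term with character $\eta$ is $\operatorname{Re}d\eta(H)$.

For $\GL_n$, the first assertion of the next lemma is due to Jacquet and Shalika \cite{JS}.

\begin{lemma}\label{expansion}
There are finitely many finite functions $\xi_j$ such that $f_v\in\sum_j\xi_j\cS(\fv)$ for all $v\in\pi$. The value at $1$ of each term of $E_Sf_v$ depends continuously on $v$.
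\end{lemma}

\begin{proof}
By moderate growth and \eqref{eq:mult}, there is an $N_0$ such that $f_v=O(\prod|z_i|^{-N_0})$ for all $v$. Let $\mathfrak l_\alpha\oplus\fn_\alpha$ be the maximal parabolic subalgebra obtained by omitting the simple root $\alpha$. We have $Z(\fg)\subseteq Z(\mathfrak l_\alpha)\oplus\fn_\alpha U(\fg)$, and $Z(\mathfrak l_\alpha)$ is finite over $Z(\fg)$. Hence $H_\alpha$ satisfies a monic equation over $Z(\fg)$ modulo $\fn_\alpha U(\fg)$. By \eqref{eq:mult}, there are a monic polynomial $b_\alpha$ and $u_\alpha\in U(\fg)$ with $b_\alpha(H_\alpha)f_v=e^\alpha f_{u_\alpha v}$. Iteration gives
\begin{equation}\label{eq:b}
b_{\alpha,k}(H_\alpha)f_v=e^{k\alpha}f_{u_\alpha^kv},
\qquad b_{\alpha,k}(x)=\prod_{i=0}^{k-1}b_\alpha(x-i).
\end{equation}

For a Fr\'echet space $E$, consider the smooth $E$-valued functions on $T'(\R)$ whose images under every element of the algebra generated by the operators $H_\alpha$, $e^\alpha$ and $e^{-\alpha}b_\alpha(H_\alpha)$ are $O(\prod|z_i|^{-N_0})$. They form a Fr\'echet space $\mathcal D_r(E)$, and $f_v\in\mathcal D_r(\C)$. We claim that $\mathcal D_r(E)\subseteq\sum\xi_j\cS(\fv,E)$, with $\xi_j$ depending only on the $b_\alpha$.

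Let $r=1$ and $f\in\mathcal D_1(E)$. The functions $b_{\alpha,k}(H_\alpha)f$ are $O(|z|^{k-N_0})$, together with all their invariant derivatives. The ideal generated by the $b_{\alpha,k}(H_\alpha)$ has finite codimension, so it contains a nonzero polynomial in the radial derivative $H$. Solving the resulting ordinary differential equation, we obtain an expansion of $f$ in powers of $|z|$ and $\log|z|$ with error $O(|z|^{k-N_0-1})$. It may be differentiated term by term. The part belonging to a given power of $|z|$ is killed by the $b_{\alpha,k}(H_\alpha)$ for large $k$. It is therefore a finite function. The eigenvalues of $H_\alpha$ on it exceed roots of $b_\alpha$ by nonnegative integers, and its logarithmic degree is less than $\deg b_\alpha$. Such functions form a finitely generated module over the polynomials on $F_1$. Borel's lemma now proves the claim for $r=1$.

The general case follows by induction, since $\mathcal D_r(E)=\mathcal D_1(\mathcal D_{r-1}(E))$ and $\cS(F_1,\mathcal D_{r-1}(E))=\mathcal D_{r-1}(\cS(F_1,E))$.

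For continuity, fix $S$ and $\theta$. There is a linear combination $e$ of translations by $T_S$, independent of $v$, which preserves the $\theta$-term and kills all other terms up to a prescribed large order. Let $g(\tau)$ be the value of $\theta^{-1}ef_v$ at the point with $z_i=e^{-\tau}$ for $i\in S$ and $z_i=1$ for $i\notin S$. If $d$ bounds the logarithmic degrees, then the value in question is
\[
\lim_{\tau\to\infty}\sum_{m\le d}\frac{(-\tau)^m}{m!}g^{(m)}(\tau).
\]
It is continuous in $v$ by the Banach--Steinhaus theorem.
\end{proof}

Taking $S=\{1,\dots,r\}$ and restoring the center, we write the full expansion as
\[
f_v(t)\sim\sum_\eta\eta(t)\,p_{\eta,v}(\log t),
\qquad \ell_\eta(v)=p_{\eta,v}(0).
\]
Then $\ell_\eta(\pi(t)v)=\delta^{1/2}\eta(t)\,p_{\eta,v}(\log t)$. By \eqref{eq:mult},
\begin{equation}\label{eq:whit}
\ell_\eta\in M_\eta(\pi),\qquad \ell_\eta X_\alpha=\psi(X_\alpha)\,\ell_{\eta e^{-\alpha}}.
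\end{equation}

\begin{prop}\label{dominant}
Let $\chi$ be dominant, let $\ell$ be the Jacquet functional on $I(\chi)$, and let $v\in I(\chi)$ satisfy $v(1)\ne0$. Then
\[
\partial(S(\ft))\,p_{\chi,v}=\partial(S(\ft))\,D_\chi .
\]
\end{prop}

\begin{proof}
Dominance will be used only in the last step.

\emph{Step 1: holomorphy.} Let $v_\mu\in I(\chi[\mu])$ be a holomorphic family. By \ref{F2}, the characters in the expansion of $f_{v_\mu}$ have the form $(u\chi\,e^\beta)[u\mu]$, with $u\in\Omega^\sigma$ and $\beta\in Q^+$. For small $\mu$ they fall into clusters around the characters $\eta_0=u\chi\,e^\beta$. Let $R_{\eta_0}(\mu)$ be the sum of $\ell_\eta(v_\mu)$ over the cluster of $\eta_0$. We claim that $R_\chi$ is holomorphic near $\mu=0$.

By \ref{F3}, the growth estimate in Lemma~\ref{expansion} is locally uniform in $\mu$. The coefficients of $b_\alpha$ are polynomials in $\mu$. The ideal generated by the $b_{\alpha,k}(H_\alpha)$ over $\C[\mu]$ contains a monic polynomial $B_\mu(H)$. Put $g_\mu(\tau)=f_{v_\mu}(\exp(-\tau H))$. Then \eqref{eq:b} gives
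\[
B_\mu(-d/d\tau)g_\mu=O(e^{-(k-rN_0)\tau}),
\]
locally uniformly in $\mu$. Let $\widehat g_\mu(s)=\int_0^\infty g_\mu(\tau)e^{s\tau}d\tau$. Integration by parts shows that $B_\mu(s)\widehat g_\mu(s)$ is holomorphic in $(\mu,s)$ for $\operatorname{Re}s<k-rN_0$. For fixed $\mu$, the residue of $-\widehat g_\mu$ at $s$ is the sum of the $\ell_\eta(v_\mu)$ with $d\eta(H)=s$. Take $k$ large and integrate over a small circle around $d\chi(H)$. We find that $\sum R_{\eta_0}$ is holomorphic, where the sum is over the finitely many $\eta_0$ with $d\eta_0(H)=d\chi(H)$.

Choose a linear combination $e$ of translations on which these $\eta_0$ take distinct values. On the cluster of each $\eta_0$, the operator $e$ satisfies a monic equation with coefficients holomorphic in $\mu$, because the logarithmic degrees are bounded. These equations are coprime near $\mu=0$. So the projection onto the cluster of $\chi$ is a polynomial in $e$ with holomorphic coefficients. Applying it to $v_\mu$ gives another holomorphic family, and the claim follows.

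Now let $v_\mu$ be the flat section through $v$, and put
\[
r_\mu(X)=\sum_{\eta\text{ in the cluster of }\chi}(\eta/\chi)(\exp X)\,p_{\eta,v_\mu}(X),
\qquad X\in\fa.
\]
Apply the claim to the derivatives of $v_\mu$ by elements of $S(\fa)$. It shows that every Taylor coefficient of $r_\mu$ at $X=0$ is holomorphic near $\mu=0$. Moreover, $r_0=p_{\chi,v}$.

\emph{Step 2: nonintegral parameters.} Suppose that $\chi[\mu]$ has no integral root. This holds outside a locally finite union of hyperplanes, since no coroot vanishes on $\fa_\C^*$. The characters $u(\chi[\mu])$ then lie in distinct classes. By \ref{F2}, $M(I(\chi[\mu]))$ is a direct sum of simple Verma modules, so there are no logarithms. Moreover, $M_{\chi[\mu]}$ is spanned by evaluation at $1$. Therefore
\[
r_\mu(X)=\sum_{u\in\Omega_\chi}c_u(\mu)\,e^{u\mu(X)},
\qquad c_1(\mu)=\kappa(\chi[\mu])\,v(1),
\]
where $\kappa$ does not depend on $v$, and the $u\mu$ are distinct.

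By Lemma~\ref{dual}, $\Omega_\chi$ is a reflection group. Let $q_1,\dots,q_m\in S(\fa)$ be its basic homogeneous invariants. We have $\partial(q_i)r_\mu=q_i(\mu)r_\mu$. Letting $\mu\to0$ shows that $r_0$ is $\Omega_\chi$-harmonic. By \cite{St64}, this means that
\begin{equation}\label{eq:harm}
r_0\in\partial(S(\ft))D_\chi.
\end{equation}

Write $q_i(x)-q_i(\mu)=\sum_je_{ij}(x,\mu)(x_j-\mu_j)$ with homogeneous $e_{ij}$, and put $\Theta=\det(e_{ij})$. Then $\Theta$ is homogeneous of degree $\deg D_\chi$, and $\Theta(u\mu,\mu)=0$ for $u\in\Omega_\chi\setminus\{1\}$. The polynomial $\Theta(\mu,\mu)$ is the Jacobian of the $q_i$. After scaling, it equals
\[
\Pi(\mu)=\prod_{O\text{ resonant}}\langle\mu,\alpha^\vee\rangle.
\]
It follows that
\begin{equation}\label{eq:top}
\bigl(\partial(\Theta(\,\cdot\,,\mu))r_\mu\bigr)(0)=\Pi(\mu)\,\kappa(\chi[\mu])\,v(1).
\end{equation}
The left side is holomorphic near $0$. Since $\chi$ has been arbitrary so far, $\kappa(\chi[\mu])$ is meromorphic on all of $\fa_\C^*$.

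\emph{Step 3: computation of $\kappa$.} Let $\eta=\chi[\mu]$ have no integral root, and suppose that the integral defining $A$ on $I(w_0\eta)$ converges absolutely. For $v'\in I(w_0\eta)$, a change of variables gives
\[
\eta(t)^{-1}f_{v'}(t)=\int_{N(\R)}v'(w_0^{-1}n)\,\psi^{-1}(tnt^{-1})\,dn .
\]
This tends to $(Av')(1)$ as $z(t)\to0$. So the coefficient of $\eta$ in $f_{v'}$ is $(Av')(1)$, while its coefficient in $f_{Av'}$ is $\kappa(\eta)(Av')(1)$. By \ref{F4} and the identity $L(s,w_0\eta)=L(s,\eta^{-1})$,
\[
\kappa(\eta)=\epsilon(w_0\eta)^{-1}\,\frac{L(0,\eta^{-1})}{L(1,\eta)}.
\]
By meromorphic continuation, this holds for all $\mu$.

\emph{Step 4: conclusion.} Since $\chi$ is dominant, $L(1,\chi[\mu])$ is holomorphic and nonzero at $\mu=0$. For the same reason, $L(0,\chi[\mu]_O^{-1})$ is singular at $\mu=0$ exactly when $O$ is resonant. In that case it has a simple pole along $\langle\mu,\alpha^\vee\rangle=0$. Thus the right side of \eqref{eq:top} is nonzero at $\mu=0$, and $r_0$ has a nonzero component in degree $\deg D_\chi$. By \eqref{eq:harm}, $r_0=\partial(c)D_\chi$ for some $c$ with nonzero constant term. Such an operator is invertible on polynomials, which proves the proposition.
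\end{proof}

\section{Whittaker Vectors and Schubert Classes}\label{s4}

Fix a dominant $\lambda\in\ft^*$, and let $\rho$ be half the sum of the positive roots. Let $\cO_\lambda$ be the category of right $\fg$-modules $M=\bigoplus_{\nu\in\lambda+Q}M_\nu$ with the following properties. The center $Z(\fg)=S(\ft)^\Omega$ acts by evaluation at $\lambda$. The space $M_\nu$ is the generalized eigenspace of $\ft$ for $\nu+\rho$, and it is finite-dimensional. The \emph{weights} of $M$, meaning the $\nu$ with $M_\nu\ne0$, lie in finitely many translates of $Q^+$.

These modules have finite length. The simple ones are the simple quotients of the Verma modules $\C_{\nu+\rho}\otimes_{U(\fb)}U(\fg)$ with $\nu\in\Omega(\lambda)\lambda$. The Verma module $L_\lambda$ with $\nu=\lambda$ is simple and occurs exactly once in each of these Verma modules. It is the only simple object with minimal annihilator; see \cite{Jan}. We write $m(M)$ for the multiplicity of $L_\lambda$ in $M$.

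For $X\in\ft$ and $x\in M_\nu$, put $X\circ x=xX-(\nu+\rho)(X)x$. This defines an action of $S(\ft)$ by $\fg$-endomorphisms that preserve every submodule.

A \emph{Whittaker vector} of $M$ is a family $\ell=(\ell_\nu)\in\prod M_\nu$ such that $\ell_\nu X_\alpha=\psi(X_\alpha)\ell_{\nu-\alpha}$ for all $\alpha>0$. These vectors form a space $\Wh(M)$, and the functor $\Wh$ is left exact. A minimal nonzero component of a Whittaker vector is $\fn$-invariant, so $\dim\Wh(L)\le1$ for simple $L$. By \ref{F5}, $\Wh(L)=0$ unless $L=L_\lambda$. Hence
\begin{equation}\label{eq:whbound}
\dim\Wh(M)\le m(M).
\end{equation}

For $\nu\in\lambda+Q$, put
\[
I_\nu=\{w\in\Omega(\lambda):w^{-1}\lambda\le\nu\}.
\]
Since $\lambda$ is dominant, this is an upper set in the Bruhat order, and $I_\lambda=\Omega(\lambda)$.

\begin{thm}\label{schubert}
Let $M\in\cO_\lambda$, and suppose that every simple submodule of $M$ is isomorphic to $L_\lambda$. For $\ell\in\Wh(M)$, $\nu\in\lambda+Q$ and $c\in S(\ft)$,
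\[
c\circ\ell_\nu=0
\quad\Longleftrightarrow\quad
(c\,\Sch_w)\circ\ell=0\ \text{ for all }w\in I_\nu .
\]
\end{thm}

We need three lemmas. The first is proved by specializing an identity from generic highest weight, in the manner of \cite{BG}.

\begin{lemma}\label{identity}
The action $\circ$ on any $M\in\cO_\lambda$ factors through $C_\lambda$. If $M$ has no weight $\le\nu$, then $\Sch_w\circ M=0$ for all $w\in I_\nu$.
\end{lemma}

\begin{proof}
Let $J$ be the set of $u\in\Omega(\lambda)$ such that $u^{-1}\lambda$ is $\ge$ some weight of $M$. Let $\Xi$ be a polynomial on $\ft^*\times\ft^*$ with $\Xi(u^{-1}\mu,\mu)=0$ for all $u\in J$. We show that $\Xi(\,\cdot\,,0)\circ M=0$. This implies the first assertion, on taking $\Xi(\xi,\mu)=q(\xi)-q(\mu)$ with $q$ invariant under $\Omega(\lambda)$. It also implies the second, by \eqref{eq:double}, because in that case $J\cap I_\nu=\varnothing$.

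The set $J$ is stable under left multiplication by the stabilizer of $\lambda$ in $\Omega$. By averaging, we may therefore assume that $\Xi$ is invariant under this stabilizer in the variable $\mu$.

Fix $x\in M_\eta$. Let $\Gamma$ be the finite set of $\beta\in Q^+$ such that $\eta-\beta$ is $\ge$ some weight of $M$. The sum $\mathfrak j$ of the weight spaces $U(\fn)_\beta$ with $\beta\notin\Gamma$ is an ideal of $U(\fn)$, and it kills $x$. So $xU(\fg)$ is a quotient of $U_\Gamma=U(\fg)/\mathfrak jU(\fg)$.

By the Poincar\'e--Birkhoff--Witt theorem, $U_\Gamma$ is a free module for left multiplication by $S(\ft)$. Extend scalars to the fraction field of $S(\ft)$, and write $\zeta+\rho$ for the resulting generic weight of the generator. The extended module has a filtration indexed by $\beta\in\Gamma$. The corresponding quotient is a sum of Verma modules with infinitesimal character $\zeta-\beta$. These infinitesimal characters are distinct, so the filtration splits.

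Identify $Z(\fg)\otimes S(\ft)$ with the ring of polynomial functions on $\ft^*/\Omega\times\ft^*$, with second coordinate $\zeta$. We have shown that a function vanishing on all the graphs
\[
\{(\Omega(\zeta-\beta),\zeta):\zeta\in\ft^*\},\qquad\beta\in\Gamma,
\]
kills the generator of $U_\Gamma$, and hence kills $x$.

The vector $x$ is also killed by a power of the maximal ideal at $(\Omega\lambda,\eta)$. We may therefore complete at this point, and completion commutes with finite intersections of ideals. In the coordinates $(\lambda+\mu,\eta+\xi)$, the completed ring consists of the power series that are invariant in $\mu$ under the stabilizer of $\lambda$. The graph indexed by $\beta$ passes through the point only if $\eta-\beta=u^{-1}\lambda$ for some $u$. Then $u\in J$, and the completed ideal of the graph consists of the series vanishing on $\mu=u\xi$. So $\Xi$ lies in all the completed ideals, and it kills $x$. Since $Z(\fg)$ acts by scalars, $\Xi$ acts on $x$ as $\Xi(\,\cdot\,,0)$.
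\end{proof}

\begin{lemma}\label{generated}
Let $M\in\cO_\lambda$ and $\ell\in\Wh(M)$. Then
\[
\Sch_w\circ\ell\in\Wh(\ell_\nu U(\fg))\quad\text{for }w\in I_\nu,
\qquad\text{and}\qquad
m(\ell_\nu U(\fg))\le\#I_\nu.
\]
\end{lemma}

\begin{proof}
Put $M'=\sum_\eta\ell_\eta U(\fg)$ and $M''=\ell_\nu U(\fg)$. Since $\psi$ is nondegenerate, $M''$ contains $\ell_\eta$ for every $\eta\le\nu$. The span of the $\ell_\eta$ is $\fn$-stable, so $M'=\sum_\eta\ell_\eta U(\fb^-)$, where $\fb^-$ is the opposite Borel subalgebra. This subalgebra can only raise weights. Hence $M'/M''$ has no weight $\le\nu$. By Lemma~\ref{identity}, $\Sch_w\circ M'\subseteq M''$ for $w\in I_\nu$. This is the first assertion.

Filter $M''$ by adjoining the finitely many nonzero $\ell_\eta$, $\eta\le\nu$, in an order compatible with $\le$. In the quotient belonging to $\eta$, the image of $\ell_\eta$ is $\fn$-invariant. By the Harish-Chandra isomorphism, the $S(\ft)$-module that it generates is a quotient of the local ring at $\eta$ of the fiber of $\ft^*\to\ft^*/\Omega$ over $\lambda$. This ring has dimension $\#\{w\in\Omega:w^{-1}\lambda=\eta\}$. So $M''$ has a filtration by at most $\#I_\nu$ quotients of Verma modules, each of which has $m\le1$.
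\end{proof}

\begin{lemma}\label{faithful}
There are $M^\natural\in\cO_\lambda$ and $\ell^\natural\in\Wh(M^\natural)$ such that the vectors $\Sch_w\circ\ell^\natural$, $w\in\Omega(\lambda)$, are linearly independent.
\end{lemma}

\begin{proof}
We apply Section~\ref{s3} to the group $\operatorname{Res}_{\C/\R}G_\C$. Its center is an induced torus, and its complexified Lie algebra is $\fg\oplus\fg$. Let $\chi$ be the character of $T(\C)$ with differential $(\lambda,\lambda)$. It is dominant, and its resonant orbits correspond to the positive integral roots. So $D_\chi$ is the product of these roots. By \cite{St64}, its annihilator in $S(\ft\oplus0)$ is the kernel of $S(\ft)\to C_\lambda$.

Index the class of $\chi$ by differentials $(\nu,\nu')$. Let $M^\natural=\bigoplus_\nu M_{(\nu,\lambda)}(I(\chi))$, with the action of the first copy of $\fg$. By \eqref{eq:whit}, the coefficients $\ell_{(\nu,\lambda)}$ of the Jacquet functional form a Whittaker vector for some nondegenerate character of $\fn$. Rescaling them by a character of $Q$, we obtain a Whittaker vector $\ell^\natural$ for $\psi$. By Proposition~\ref{dominant}, $c\circ\ell^\natural=0$ implies $\partial(c)D_\chi=0$, and so $c=0$ in $C_\lambda$.
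\end{proof}

\begin{proof}[Proof of Theorem~\ref{schubert}]
Replacing $\ell$ by $c\circ\ell$, we may take $c=1$. If $\ell_\nu=0$, then $\Sch_w\circ\ell=0$ for $w\in I_\nu$ by Lemma~\ref{generated}.

Conversely, suppose that $\Sch_w\circ\ell=0$ for all $w\in I_\nu$. Consider the Whittaker vector $\widetilde\ell=(\ell,\ell^\natural)$ of $M\oplus M^\natural$. Projection to the first summand gives an exact sequence
\[
0\longrightarrow M_0\longrightarrow\widetilde\ell_\nu U(\fg)\longrightarrow\ell_\nu U(\fg)\longrightarrow0.
\]
By Lemma~\ref{generated}, the vectors $\Sch_w\circ\widetilde\ell=(0,\Sch_w\circ\ell^\natural)$, $w\in I_\nu$, belong to $\Wh(M_0)$. They are linearly independent by Lemma~\ref{faithful}. Using \eqref{eq:whbound} and Lemma~\ref{generated} again, we obtain
\[
m(M_0)\ge\#I_\nu\ge m(\widetilde\ell_\nu U(\fg)).
\]
Hence $m(\ell_\nu U(\fg))=0$. Every nonzero submodule of $M$ contains a copy of $L_\lambda$, so $\ell_\nu=0$.
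\end{proof}

\section{Proof of the Main Theorem}\label{s5}

Let $\pi$ be irreducible and $\psi$-generic, with Harish-Chandra module $V$. For a character $\eta$ of $T(\R)$, put
\[
P_\eta=\{p_{\eta,v}:v\in\pi\}.
\]
This is a finite-dimensional space of polynomials, stable under differentiation. By the continuity in Lemma~\ref{expansion}, it does not change if $v$ is restricted to $V$. We first determine these spaces.

\begin{thm}\label{coefficients}
Formula \eqref{eq:E} holds. If $\eta$ lies in the class of $\chi\in\cE(\pi)$, then
\[
P_\eta=\operatorname{span}\{\partial(\Sch_w)D_\chi:\ w\in\Omega(d\chi),\ \chi_w\le\eta\}.
\]
For all other characters, $P_\eta=0$.
\end{thm}

\begin{proof}
Let $\pi$ be a constituent of $I(\chi_0)$. Fix $u\in\Omega^\sigma$, and put $\chi=(u\chi_0)^+$ and $\lambda=d\chi$. For a subquotient $\pi'$ of $I(\chi_0)$, let $M^\chi(\pi')\in\cO_\lambda$ be the sum of the $M_\eta(\pi')$ over the class of $\chi$.

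By \ref{F1} and \ref{F2}, some irreducible constituent $\pi'$ satisfies $m(M^\chi(\pi'))>0$. The annihilator of its Harish-Chandra module $V'$ kills $L_\lambda$, and so is minimal. Let $L$ be a simple submodule of $M^\chi(\pi')$, with annihilator $\mathfrak i$. Then $\mathfrak iV'$ is a Harish-Chandra submodule on which $L$ vanishes. Thus $\mathfrak iV'=0$, the ideal $\mathfrak i$ is minimal, and $L\simeq L_\lambda$. In particular, $M^\chi(\pi')$ satisfies the hypothesis of Theorem~\ref{schubert}.

The generator of $L$ gives an embedding $\pi'\hookrightarrow I(\chi)$ by \ref{F1}. Its image is spanned by vectors with $v(1)\ne0$. By Proposition~\ref{dominant}, the Jacquet functional does not vanish on this image. So $\pi'$ is generic, and \ref{F3} gives $\pi'=\pi$. Consequently $\chi\in\cE(\pi)$, and Proposition~\ref{dominant} gives
\[
P_\chi=\partial(S(\ft))D_\chi.
\]
By \ref{F2}, the module $M(\pi)$ involves no classes other than those of the $u\chi_0$. This proves the last assertion. It also proves \eqref{eq:E}, since the argument applies with any element of $\cE(\pi)$ in place of $\chi_0$.

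Let $\ell^{(\chi)}$ be the family of the $\ell_\eta$ with $\eta$ in the class of $\chi$. By \eqref{eq:whit}, it is a Whittaker vector of $M^\chi(\pi)$. For $c\in S(\ft)$ we have $(c\circ\ell_\eta)(v)=(\partial(c)p_{\eta,v})(0)$. So $c\circ\ell_\eta=0$ exactly when $\partial(c)P_\eta=0$. Theorem~\ref{schubert} with $\nu=\lambda$ now shows that $c\circ\ell^{(\chi)}=0$ exactly when $\partial(c)D_\chi=0$. Applying the same theorem with $\nu=d\eta$, we obtain
\[
\partial(c)P_\eta=0
\quad\Longleftrightarrow\quad
\partial(c)\partial(\Sch_w)D_\chi=0\ \text{ for all }w\in I_{d\eta}.
\]
By Lemma~\ref{identity}, the action of $S(\ft)$ on $D_\chi$ factors through $C_\lambda$. Since $I_{d\eta}$ is an upper set, the span in the statement is stable under differentiation. It has the same annihilator as $P_\eta$, so the two spaces are equal.
\end{proof}

We now work on $T'(\R)$. Let $\cP$ be the span of the finite functions $\eta(t)p(\log t)$ with $p\in P_\eta$. It is stable under translation. By Theorem~\ref{coefficients}, it is the module over the polynomials on $\fv$ generated by the functions $\chi_w\cdot(\partial(\Sch_w)D_\chi)\circ\log$. Put $\cK=\cP\cdot\cS(\fv)$. Theorem~\ref{main} asserts that
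\[
\{f_v:v\in\pi\}=\cK.
\]
Choose generators $\xi_1,\dots,\xi_m$ of $\cP$, each involving a single character, which form a basis of a translation-stable space. Let $\cP_S$ be the space of restrictions to $T_S$ of the elements of $\cP$.

\begin{lemma}\label{walls}
For every $S$ and $v$, each term of $E_Sf_v$ belongs to $\cP_S$ as a function of $z_S$.
\end{lemma}

\begin{proof}
Translating $v$, we may evaluate at $z_{S^c}=1$. Fix a character $\theta$ of $T_S$. Let $\partial(c)$ be a constant coefficient operator in $\log z_S$ that kills every polynomial $p$ with $\theta p\in\cP_S$. It then has the same property for every $\theta'=\theta e^{-\beta}|_{T_S}$ with $\beta\in Q^+$. Let $\ell'_{\theta'}(v)$ be the value at $1$ of $\partial(c)$ applied to the polynomial of $\theta'$ in $E_Sf_v$. These functionals are continuous by Lemma~\ref{expansion}. We must show that $\ell'_\theta=0$.

If this fails, choose a minimal such $\theta'$ with $\ell'=\ell'_{\theta'}\ne0$. By \eqref{eq:mult} and minimality, $\ell'$ is an eigenfunctional for $\fn$. The function $t\mapsto\delta(t)^{-1/2}\ell'(\pi(t)v)$ on $T_{S^c}$ has the expansion
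\[
\sum_{\eta|_{T_S}=\theta'}\eta(t)\,(\partial(c)p_{\eta,v})(\log t),
\]
which is zero by the choice of $c$. Let $H'$ be the sum of the $H_\alpha$ belonging to the variables in $S^c$. Then $h_v(\tau)=\ell'(\pi(\exp(-\tau H'))v)$ decreases faster than every exponential as $\tau\to\infty$.

Let $v_1,\dots,v_k$ generate $V$ over $U(\fn)$, and write $H'v_i=\sum u_{ij}v_j$ with $u_{ij}\in U(\fn)$. Since $\ell'$ is an $\fn$-eigenfunctional, the vector $(h_{v_i})$ satisfies a first-order linear system whose coefficients are polynomials in $e^{-\tau}$. By Gronwall's inequality, a nonzero solution cannot decrease faster than every exponential. So $\ell'(v_i)=0$ for all $i$. Then $\ell'$ vanishes on $V$, and hence on $\pi$. This is a contradiction.
\end{proof}

\begin{lemma}\label{borel}
Let $f\in\cA$. Suppose that, for every $S$, each term of $E_Sf$ belongs to $\cP_S$ as a function of $z_S$. Then $f\in\cK$.
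\end{lemma}

\begin{proof}
Elements of $\cK$ satisfy the hypothesis, so we may subtract them from $f$. The sets $S$ with $E_Sf\ne0$ form a family closed under taking subsets, where $E_\varnothing f=f$. We use induction on its size. If it is empty, then $f=0$. Otherwise let $S$ be a maximal member.

The coefficients of $E_Sf$ have zero expansion along every hyperplane $z_i=0$ with $i\notin S$. By Taylor's formula in the variable of smallest absolute value, they lie in the Fr\'echet space $\cS_0$ of Schwartz functions of $z_{S^c}$ that vanish to infinite order on these hyperplanes. Put $\xi_j^S(z)=\xi_j(z_S,1)$. These functions generate $\cP_S$ over the polynomials in $z_S$ and $\bar z_S$. So
\[
E_Sf=\sum_j\xi_j^S\,\widehat\varphi_j
\]
for formal power series $\widehat\varphi_j$ in these variables with coefficients in $\cS_0$. By Borel's lemma, $\widehat\varphi_j$ is the Taylor series of a smooth compactly supported $\cS_0$-valued function $\varphi_j$ of $z_S$.

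Put $f_1=\sum\xi_j^S\varphi_j$. By translation stability, $\xi_j^S=\sum_kc_{jk}(z_{S^c})\xi_k$ with finite functions $c_{jk}$. Multiplication by a finite function preserves $\cS_0$, so $f_1\in\cK$. We have $E_Sf_1=E_Sf$, and $E_{S'}f_1=0$ for $S'\not\subseteq S$. The induction hypothesis therefore applies to $f-f_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemmas~\ref{expansion}, \ref{walls} and~\ref{borel} show that $f_v\in\cK$ for all $v$. It remains to prove the reverse inclusion.

Let $\mathfrak u$ be the space of real points of the sum of the simple root spaces. For $X\in\mathfrak u$ we have $\psi(t\exp(X)t^{-1})=\exp(i\langle z(t),X\rangle)$, for a perfect real pairing of $\fv$ with $\mathfrak u$. By Fourier inversion,
\[
\varphi f_v=f_{\varphi*v},
\qquad
\varphi*v=\int_{\mathfrak u}\widehat\varphi(X)\,\pi(\exp X)v\,dX,
\qquad\varphi\in\cS(\fv).
\]
By moderate growth, $(\varphi,v)\mapsto\varphi*v$ is continuous.

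Let $\cK_0$ be the space of germs at $z=0$ of elements of $\cK$. It is generated by the $\xi_j$ over the local ring of smooth germs at $0\in\fv$, whose maximal ideal we call $\mathfrak m$. The germs of the $f_v$ form a submodule.

Let $d$ be the largest order of the $\xi_k$, and fix $j$. By the definition of $\cP$, some $f_v$ has $\xi_j$ as a term of its expansion. After applying a linear combination of translations, we may assume that it has no other term of order $\le d$. Write $f_v=\sum\xi_k\varphi_k$. Comparing the terms of order $\le d$ gives $\xi_j-\sum\varphi_k(0)\xi_k\in\mathfrak m\cK_0$. Hence $\xi_j\equiv f_v$ modulo $\mathfrak m\cK_0$. By Nakayama's lemma, the germs of the $f_v$ exhaust $\cK_0$.

We thus have $\varepsilon>0$ and vectors $v_j$ such that $f_{v_j}=\xi_j$ for $|z|<\varepsilon$. Translate these vectors by $\exp(-kH)$, and use the translation stability of the span of the $\xi_j$. We obtain vectors $v_{j,k}$ with $f_{v_{j,k}}=\xi_j$ for $|z|<e^k\varepsilon$. Each seminorm of $v_{j,k}$ grows at most exponentially in $k$.

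A partition of unity writes any $\varphi\in\cS(\fv)$ as $\sum_{k\ge0}\varphi_k$, where $\varphi_k$ is supported in $|z|<e^k\varepsilon$ and tends to zero in $\cS(\fv)$ faster than every exponential. Then $v=\sum_k\varphi_k*v_{j,k}$ converges in $\pi$, and $f_v=\xi_j\varphi$.
\end{proof}

\section{Poles of Hecke Integrals and Langlands L-factors}\label{s6}

We first check that $\dim V_\omega(s_0)$ is the pole order of $L(s,\pi,r_\omega)$ at $s_0$. Definition \eqref{eq:Vs} makes sense for every semisimple representation of the Weil group of $\R$, and it is additive. For $|x|^a\operatorname{sgn}^\varepsilon$ with $\varepsilon\in\{0,1\}$, the space is nonzero exactly when $s_0+a=-k$ with $k\ge0$ and $k\equiv\varepsilon\pmod2$. These points are the poles of $\Gamma_\R(s+a+\varepsilon)$. For the representation induced from $x^a\bar x^b$ with $a-b>0$, the element $y$ exchanges the two eigenlines of $\Lambda$. The space has dimension one if $s_0+a\in\Z_{\le0}$, and is zero otherwise. These points are the poles of $\Gamma_\C(s+a)$.

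Let $K\subseteq G^\vee_\Lambda$ be the centralizers in $G^\vee$ of $y$ and of $y^2=\exp(2\pi i\Lambda)$. The group $G^\vee_\Lambda$ is connected, since the derived group of $G^\vee$ is simply connected. Let $P^-_\Lambda$ be its parabolic subgroup defined by the nonpositive eigenvalues of $\operatorname{ad}\Lambda$. We use two standard properties of the parameter.

\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} If $\pi$ is a constituent of $I(\chi)$, then $\phi$ can be conjugated so that $y=y_\chi$ and $\Lambda\in\Ad(G^\vee_{d\chi})\,d\chi$ \cite[Propositions~1.11 and~6.16]{ABV}.
\item\label{L2} If $\pi$ is generic, then $L(s,\Ad\circ\phi)$ is holomorphic at $s=1$. This goes back to Kostant and Vogan; see \cite[Appendix~B]{GI} and \cite{Ara}.
\end{enumerate}

For the adjoint representation and $s=1$, the space \eqref{eq:Vs} is the orthogonal complement of $\operatorname{Lie}K+\operatorname{Lie}P_\Lambda^-$ in $\operatorname{Lie}G^\vee_\Lambda$. So \ref{L2} says that $KP^-_\Lambda$ is open and dense in $G^\vee_\Lambda$.

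\begin{proof}[Proof of Theorem~\ref{poles}]
For $\chi\in\cE(\pi)$, put
\[
J_\chi=\{w\in\Omega(d\chi):\ \chi_w(\omega(x))\,|x|^{s_0}=x^{-k}\text{ for some }k\in\Z_{\ge0}\}.
\]
If $w\in J_\chi$ and $\chi_{w'}\le\chi_w$, then $w'\in J_\chi$, because $\omega$ is dominant. Let $d(\chi,w)$ be the least integer $k\ge0$ such that $\partial(\omega)^k\partial(\Sch_w)D_\chi=0$. Put
\[
d=\max\{d(\chi,w):\chi\in\cE(\pi),\ w\in J_\chi\},
\]
with $d=0$ if the set is empty. We show that both numbers in the theorem equal $d$.

\emph{The pole order.} By Theorems~\ref{main} and~\ref{coefficients}, the functions $(\delta^{-1/2}W)(\omega(x))\Phi(x)$ span the same space as the functions
\[
\chi_w(\omega(x))\,p(\omega\log|x|)\,\Phi(x),
\qquad p\in P_{\chi_w},\quad\Phi\in\cS(\R).
\]
This gives convergence and meromorphic continuation. The Mellin transform of such a function can have a pole at $s_0$ only if $w\in J_\chi$. In that case its maximal order, as $\Phi$ varies, is one more than the degree of $p$ on the line $\R\omega$. Since $P_{\chi_w}$ is stable under differentiation, the maximum over $p$ is the least $k$ with $\partial(\omega)^kP_{\chi_w}=0$. By Theorem~\ref{coefficients}, the maximal pole order is $d$.

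\emph{The dimension.} Every Borel subgroup of $G^\vee$ fixes a unique line in $V_\omega$. The stabilizer of a line in $Y_\omega\cap V_\omega(s_0)$ is a $y$-stable parabolic subgroup. It contains a $y$-stable Borel subgroup with a $y$-stable maximal torus \cite[Section~7]{St68}. Conjugate this pair to $(B^\vee,T^\vee)$. Then $y\in T^\vee\sigma$. By \ref{L1} and \cite[Lemma~6.5]{Bor}, $y$ is $T^\vee$-conjugate to $y_{u\chi_0}$ for some $u\in\Omega^\sigma$, where $\chi_0$ is as in \eqref{eq:E}. So we may assume that $y=y_\chi$ with $\chi\in\cE(\pi)$.

Conversely, every $\chi\in\cE(\pi)$ arises in this way by \ref{L1}. Thus the $y$-stable Borel subgroups form finitely many $K$-orbits, each of which becomes $\mathcal C=K\cdot B^\vee$ after a conjugation that makes $y=y_\chi$. Two such conjugations differ by an element of $K$. Hence, by \ref{L1}, $\Lambda=\Ad(h)\lambda$ with $\lambda=d\chi$ and $h\in G_\lambda^\vee$. Let $\mathcal Z_\chi$ be the set of points of $\mathcal C\subseteq\cB_\lambda$ whose lines lie in $V_\omega(s_0)$. The projectivization of $Y_\omega\cap V_\omega(s_0)$ is the union of the images of the $\mathcal Z_\chi$.

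The element $y$ acts on the line of every point of $\mathcal C$ by the scalar $y_{\chi\circ\omega}$. This scalar equals $e^{-\pi is_0}$ exactly when $\chi(\omega(x))|x|^{s_0}$ is algebraic. Now take a point $hbw$ of $\cB_\lambda$, with $b$ in the opposite Borel subgroup of $G_\lambda^\vee$. Its line is spanned by $hbw\,v_\omega$. Since $\lambda$ is dominant, the eigenvalues of $\Lambda$ involved in this vector lie in $\langle w^{-1}\lambda,\omega\rangle-\Z_{\ge0}$, and $\langle w^{-1}\lambda,\omega\rangle$ itself occurs. It follows that
\[
\mathcal Z_\chi=\bigcup_{w\in J_\chi}\mathcal C\cap h\cB^w.
\]

The dimension of the image of $\mathcal Z_\chi$ depends only on the double coset $KhP_\lambda^-$, which is open and dense by \ref{L2}. So we may assume that $h$ is generic. By Kleiman's theorem \cite{Kle}, $\mathcal C\cap h\cB^w$ is then the support of an effective cycle $Z_w$, possibly zero, with class $\Sch_w\cap[\mathcal C]$.

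Identify $X\in\ft$ with its class in $H^2(\cB_\lambda)$. Since $\mathcal C$ is the flag variety of $K$, the Weyl dimension formula and Lemma~\ref{dual} give $\int_{\mathcal C}e^X=c_\chi D_\chi(X)$ with $c_\chi>0$. Therefore
\[
\int_{Z_w}e^X=c_\chi\,\bigl(\partial(\Sch_w)D_\chi\bigr)(X).
\]
The class $\omega$ is the pullback of the hyperplane class under $\cB_\lambda\to\mathbb P(V_\omega)$. Its $k$-th power has zero product with $Z_w$ if $k$ exceeds the dimension of the image of $Z_w$. Otherwise the product is a nonzero effective class, which has positive degree with respect to an ample $X$. So the image of $Z_w$ has dimension $d(\chi,w)-1$, where the empty set has dimension $-1$.

Taking the maximum over $\chi$ and $w$ gives $\dim(Y_\omega\cap V_\omega(s_0))=d$. This number is at most $\dim V_\omega(s_0)$, and $L(s,\pi,r_\omega)$ has no zeros. Hence the normalized integrals are entire.
\end{proof}

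\end{document}
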